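\documentclass[11pt]{article}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Almost toric manifolds are Calabi-Yau or uniruled}
\author{Claude}
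\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the classification of Leung and Symington, a closed symplectic four-manifold with an almost toric fibration (ATF) is either Calabi-Yau or a blowup of a rational or ruled surface. We prove the corresponding dichotomy in every dimension: a closed almost toric manifold either has vanishing real first Chern class or has a non-zero genus zero Gromov-Witten invariant with a point constraint. The main tool is a formula for an arbitrary Lagrangian torus in an arbitrary closed symplectic manifold. It identifies the constant terms of the powers of the leading disk potential with descendant invariants of a point. The torus to which we apply it is found by maximizing a height function over the base.
\end{abstract}

\tableofcontents

\section{Introduction}
This paper produces holomorphic spheres from a singular Lagrangian torus fibration, in any dimension and without assuming a complex structure or a group action.

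\subsection{From ATF to the first Chern class}
Let $(X,\omega)$ be a closed connected symplectic $2n$-manifold. Following \cite{symington,LS}, an {\bf almost toric fibration (ATF)} is a smooth surjection $\pi:X\rightarrow B$ onto an $n$-manifold with corners, with connected fibers and the following local form. Near each point of $X$, in suitable Darboux coordinates and suitable coordinates on $B$, the map $\pi$ is a product of blocks of three kinds:
\begin{itemize}
\item {\bf regular}: $(x,y)\mapsto x$;
\item {\bf elliptic}: $(x,y)\mapsto \frac12(x^2+y^2)\in[0,\infty)$;
\item {\bf focus-focus}: $(z,w)\mapsto q=\bar z w\in\CC$, where $z=x_1+ix_2$ and $w=y_1+iy_2$.
\end{itemize}
Such fibrations also appear under the name of toric-focus systems (\cite{RWZ}). As Symington observed in dimension four, the boundary divisor $\pi^{-1}(\partial B)$ is Poincar\'e dual to $c_1(X,\omega)$. So either $c_1$ vanishes in real cohomology, in which case we call $X$ {\bf Calabi-Yau}, or $c_1\cdot[\omega]^{n-1}>0$.

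In dimension four the second alternative is well understood. Leung and Symington \cite{LS} showed that $X$ is a rational surface or a blowup of an elliptic ruled surface. Li, Min and Ning \cite{LMN} showed that on these manifolds every symplectic form with $c_1\cdot[\omega]>0$ admits an ATF. By the theorem of Liu and Ohta-Ono (\cite{Liu,OO}), this inequality alone already forces a symplectic $4$-manifold to be covered by holomorphic spheres. For projective manifolds of any dimension, the analogous statement is due to Miyaoka and Mori \cite{MM}.

These results rest on the geometry of affine surfaces, on Seiberg-Witten theory and on reduction modulo $p$. None of these applies to a symplectic manifold of dimension six or more. Recall that $X$ is {\bf uniruled} if some genus zero Gromov-Witten invariant $\langle \pt,a_2,\cdots,a_k\rangle_A$ with $A\neq0$ is non-zero (\cite{HLR}).

\begin{question}\label{question}
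Is every closed almost toric manifold with $c_1\cdot[\omega]^{n-1}>0$ uniruled?
\end{question}

\subsection{From ATF to rational curves}
Our main result is that the answer is yes.

\begin{theorem}[Lemma \ref{lem:c1}+Theorem \ref{thm:main}]\label{thm:intromain}
Let $\pi:(X,\omega)\rightarrow B$ be an ATF of a closed connected symplectic $2n$-manifold. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\partial B\neq\emptyset$;
\item $c_1(X,\omega)\neq0$ in $H^2(X;\RR)$;
\item $c_1(X,\omega)\cdot[\omega]^{n-1}>0$;
\item $(X,\omega)$ is uniruled.
\end{enumerate}
\end{theorem}

When these conditions hold, every point of $X$ lies on a non-constant $J$-holomorphic sphere, for every tame $J$. They hold in particular when the fibration comes from $n$ globally defined commuting functions, since then $B$ immerses in $\RR^n$. It also follows that a symplectic log Calabi-Yau pair $(X,D)$ with $D\neq\emptyset$, of any dimension, can have an almost toric presentation in the sense of \cite{LMN} only if $X$ is uniruled.

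\begin{rmk}
McDuff \cite{McDuff} proved that closed Hamiltonian $S^1$-manifolds are uniruled, which covers toric and semitoric systems. A general ATF carries only local circle actions, and many of the $4$-manifolds in \cite{LMN} have no Hamiltonian circle action at all.
\end{rmk}

\subsection{From disks to spheres}
In Section \ref{section:potential} we attach to every Lagrangian torus $L\subseteq X$ a {\bf height} $\Psi(L)\in(0,\infty]$. It is the smallest area at which Maslov index two disks have a non-zero count, once the bubbling of smaller disks has been accounted for. If it is finite, the counts $n_\beta$ in this area form the {\bf leading potential}
\[W_L=\sum n_\beta\,e^\beta\in\RR[H_2(X,L;\ZZ)].\]
We do not assume that $L$ is monotone or unobstructed. For $\alpha\in H_2(X,L;\ZZ)$ with $\partial\alpha=0$ and Maslov index $\mu(\alpha)=2d>0$, let
\[\GW(\alpha):=\sum_{A\in H_2(X;\ZZ),\ A\mapsto\alpha}\langle\tau_{d-2}(\pt)\rangle_A\]
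be the sum of the genus zero descendant invariants of a point. We set $\GW(\alpha)=0$ if $d=1$.

\begin{theorem}[Section \ref{section:periodproof}]\label{thm:period}
Let $L$ be a Lagrangian torus of finite height in a closed symplectic manifold. If $\partial\alpha=0$, $\mu(\alpha)=2d>0$ and $\omega(\alpha)\leq d\,\Psi(L)$, then
\[\GW(\alpha)=\pm\frac{1}{d!}\cdot\big(\text{the coefficient of }e^\alpha\text{ in }W_L^{\,d}\big).\]
\end{theorem}

For monotone tori this is, up to sign, the quantum periods theorem of Tonkonog \cite{Tonkonog}, whose proof develops a neck stretching idea of Cieliebak and Mohnke \cite{CM}. Our proof applies Stokes' formula to moduli spaces of disks with one interior marked point. Spheres enter through the boundary stratum where the boundary circle of the disk shrinks to a point.

The rest of the argument goes as follows. The function $\Psi$ is concave and piecewise affine on the regular part of $B$. It is finite there because of the small disks near $\partial B$. We show that its supremum is attained, if necessary after sliding the focus-focus locus out of the way. At the maximum, the Newton polytope of $W_L$ contains the origin. By a theorem of Duistermaat and van der Kallen \cite{DvdK}, some power of $W_L$ then has a constant term, and Theorem \ref{thm:period} applies.

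Several ingredients are borrowed. The height is a Maslov index two variant of the invariant of Shelukhin, Tonkonog and Vianna \cite{STV}, and its concavity is proved as theirs is, by Fukaya's trick \cite{Fukaya10}. See also \cite{Yuan} for potentials of non-monotone Lagrangians. The idea that disks define a Maurer-Cartan element in the chains of the loop space, with a correction from spheres in the equivariant version, is Fukaya's \cite{Fukaya06}. Our finite-dimensional model for those chains follows Irie \cite{Irie} and Wang \cite{Wang}. The sliding is a version of Symington's nodal slide \cite{symington}. For virtual chains we rely on the theory of Fukaya, Oh, Ohta and Ono, and the facts we use are listed in Section \ref{section:facts}.

\medskip
\noindent{\bf Structure of the paper:} Section \ref{section:potential} constructs $\Psi(L)$ and $W_L$. Section \ref{section:period} proves Theorem \ref{thm:period} and derives a criterion for uniruledness. Fibrations enter only in Section \ref{section:proof}, where we prove Theorem \ref{thm:intromain}.

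\medskip
\noindent{\bf Convention:} Tori are oriented and spin, so all Maslov indices are even. Signs follow the Koszul rule, with each boundary marked point shifting the degree by one as in the bar complex. We write $\pm$ for an overall sign whose value plays no role.

\section{Leading potential $W_L$}\label{section:potential}

\subsection{General facts and notations}\label{section:facts}
Let $L\subseteq X$ be a Lagrangian torus, identified with $T=\RR^n/\ZZ^n$, and let $J$ be a tame almost complex structure. Let $G\subseteq H_2(X,L;\ZZ)$ be the monoid generated by the classes of $J$-holomorphic disks and spheres. It has finitely many elements below any given area.

For $k\geq0$, let $\MM_{k+1}(\beta)$ be the space of stable disks in class $\beta$ with boundary marked points $z_0,\cdots,z_k$ in cyclic order. For $(k,\beta)\neq(0,0)$, let $\MM_{k,1}(\beta)$ be the space of stable disks with $k$ cyclically ordered boundary marked points and one interior marked point. These are the spaces underlying the operators $\mm$ and $\mathfrak p$ of \cite{FOOO}. We use the following facts; see \cite[Section 3.8, Chapters 7 and 8]{FOOO} for the spaces, and \cite[Chapters 7--10, 17, 21, 22]{FOOO2} and \cite{Fukaya10} for the de Rham formalism.

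\begin{enumerate}[label=(V\arabic*)]
\item $\MM_{k+1}(\beta)$ and $\MM_{k,1}(\beta)$ are compact oriented Kuranishi spaces with corners, of dimensions $n+\mu(\beta)+k-2$ and $n+\mu(\beta)+k-1$. The maps to $L$ and to the moduli of domains are strongly smooth. Cyclic relabeling acts on $\MM_{k,1}(\beta)$ and multiplies the orientation by $(-1)^{k-1}$.

\item The boundary of either space is the union of the fiber products over $L$ in which a disk of some $\MM_{l+1}(\beta')$ is attached by its point $z_0$ to a marked point of a disk of the same type. When $\partial\beta=0$, the space $\MM_{0,1}(\beta)$ has additional closed boundary components
\[\MM^{\mathrm{sph}}_{2}(A)\times_X L,\qquad A\mapsto\beta.\]
They consist of stable spheres with two marked points, one of which maps to $L$.

\item Attach outer collars, that is, give each boundary node $e$ a length $t_e\in[0,1]$, so that the fiber products in (V2) become the faces $t_e=1$. Any finite collection of these spaces has CF-perturbations which are compatible with (V2) and with cyclic relabeling, are trivial for $\beta=0$, and make $\ev_0:\MM_{k+1}(\beta)\rightarrow L$ strongly submersive. Stokes' formula and the composition formula for fiber products hold.

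\item Any two choices of $J$ and of these data on the spaces $\MM_{k+1}(\beta)$ are joined by a version parametrized by $s\in[0,1]$, in which $(s,\ev_0)$ is strongly submersive.
\end{enumerate}
We never need compatibility with forgetting marked points.

To stay within finitely many spaces, fix $\varepsilon>0$ smaller than half the area of every non-zero element of $G$. Define the {\bf level} of $(k,\beta)$ to be $\omega(\beta)+\varepsilon(k-1)$. It is additive under gluing. All equations below are taken modulo components of level greater than some $E$, which is chosen large enough to include the components under discussion. Inductions over pairs $(k,\beta)$ are ordered first by area and then by $k$.

\subsection{The Maurer-Cartan element $\mm$}
For $k\geq0$ and $v\in\ZZ^n$, define the space of {\bf rooted polygons}
\[Q_k(v):=T\times E_k(v),\qquad E_k(v):=\{(y_0,\cdots,y_k)\in(\RR^n)^{k+1}\,|\,\textstyle\sum y_j=v\}.\]
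The point $(x;y_0,\cdots,y_k)$ has root $x$ and vertices $x_i=x+y_0+\cdots+y_{i-1}\in T$ for $1\leq i\leq k$. Intrinsically, the $y_j$ are homotopy classes of paths between consecutive points. Recording the boundary arcs of a disk gives a map
\[\ev:\MM_{k+1}(\beta)\rightarrow Q_k(\partial\beta).\]
It is strongly smooth because $Q_k(v)\rightarrow T^{k+1}$ is a covering. Inserting a polygon at the $i$-th vertex of another, and concatenating the adjacent paths, defines
\[\circ_i:Q_k(v)\times_T Q_l(v')\rightarrow Q_{k+l-1}(v+v').\]

Let $\OO_k(v)$ be the complex of smooth forms on $T$ with values in the compactly supported currents on $E_k(v)$. We view an element $\xi$ as a continuous $\Omega(T)$-linear map $\Omega(Q_k(v))\rightarrow\Omega(T)$. It is graded by the degree of this map, and the differential is $\partial=[d,\cdot\,]$. Since $E_k(v)$ is an affine space,
\begin{equation}\label{equ:acyclic}
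H^*(\OO_k(v))\cong H^*(T).
\end{equation}
In particular, closed elements of negative degree are exact. This is the reason for recording the arcs.

For any smooth map $Y\rightarrow T$, pulling back the family of currents $\xi$ gives a fiber integration $\xi_Y:\Omega(Y\times_TQ_k(v))\rightarrow\Omega(Y)$. The compositions
\[(\eta\circ_i\xi)(\varphi):=\eta\big(\xi_{Q}(\circ_i^*\varphi)\big),\]
where the polygon space $Q$ of $\eta$ maps to $T$ by its $i$-th vertex, make $\OO$ a differential graded operad. Let
\[\fg:=\bigoplus\OO_k(\partial\beta),\]
the sum being over $k\geq0$ and $\beta\in G$, with $k\geq2$ if $\beta=0$. With the Gerstenhaber bracket this is a nilpotent differential graded Lie algebra. The Lie degree of a component $\xi_{k,\beta}$ is $\deg\xi_{k,\beta}+k+\mu(\beta)-1$.

Put $\mm_{k,\beta}(\varphi):=\pm(\ev_0)_!\,\ev^*\varphi$, with the sign used for the $A_\infty$ operations. By (V1)--(V3),
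\begin{equation}\label{equ:MC}
\deg\mm_{k,\beta}=2-k-\mu(\beta),\qquad \partial\mm+\tfrac12[\mm,\mm]=0.
\end{equation}
The only non-zero component with $\beta=0$ is $\mm_{2,0}$.

An element $\xi$ of Lie degree zero, all of whose components have $\beta\neq0$, acts on solutions of (\ref{equ:MC}) by the {\bf gauge transformation}
\[e^\xi\cdot\mm=\mm-\partial\xi+[\xi,\mm]+\cdots.\]
If $\xi$ has a single component $(k,\beta)$, this changes $\mm_{k,\beta}$ by $-\partial\xi$. Apart from that, it changes only $\mm_{k+1,\beta}$ and components of larger area.

\subsection{Height $\Psi(L)$}
We say that $\mm$ is {\bf $\lambda$-reduced} if $\mm_{k,\beta}=0$ whenever $\mu(\beta)\geq2$ and $\omega(\beta)<\lambda$. This is automatic for small $\lambda$.

Suppose $\mm$ is $\lambda$-reduced, and let $\beta$ have area $\lambda$ and $\mu(\beta)\geq2$. In any decomposition of $\beta$ into two non-zero classes of $G$, one summand has Maslov index at least $2$ and area less than $\lambda$. So (\ref{equ:MC}) becomes
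\[\partial\mm_{k,\beta}+[\mm_{2,0},\mm_{k-1,\beta}]=0.\]
If $\mu(\beta)=2$, then $\mm_{0,\beta}$ is a closed function on $T$, hence a constant $n_\beta$. If $n_\beta=0$, or if $\mu(\beta)\geq4$, then every non-zero $\mm_{k,\beta}$ has negative degree. By (\ref{equ:acyclic}) and induction on $k$, they can all be removed by gauge transformations.

We can therefore increase $\lambda$ until some $n_\beta$ is non-zero.

\begin{definition}
The {\bf height} $\Psi(L)$ is the value of $\lambda$ at which this happens, and is $\infty$ if it happens for no $E$. The classes $\beta$ with $\omega(\beta)=\Psi(L)$, $\mu(\beta)=2$ and $n_\beta\neq0$ are the {\bf leading classes}, and $W_L:=\sum n_\beta e^\beta$ is summed over them.
\end{definition}

\begin{lemma}\label{lem:invariant}
$\Psi(L)$ and $W_L$ do not depend on $J$, the perturbations or the gauge transformations. In particular, they are invariant under Hamiltonian isotopy.
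\end{lemma}

\begin{proof}
Let $\mm^0$ and $\mm^1$ be $\lambda$-reduced elements obtained from two sets of choices. It suffices to show that they have the same numbers $n_\beta$ in area $\lambda$.

Define $\widetilde\fg$ like $\fg$, using forms on $[0,1]\times T$. By (V4), the two original elements are the ends of a Maurer-Cartan element of $\widetilde\fg$. Applying gauge transformations of the form $e^{(1-s)\xi}$ and $e^{s\xi}$, we obtain a Maurer-Cartan element $\widetilde\mm$ with ends $\mm^0$ and $\mm^1$.

Its components with $\mu\geq2$ and area less than $\lambda$ have degree at most $0$, and they vanish at both ends. Since $H^{j}([0,1]\times T,\{0,1\}\times T)=0$ for $j\leq0$, the induction above removes them without changing the ends. Then for $\omega(\beta)=\lambda$ and $\mu(\beta)=2$, the function $\widetilde\mm_{0,\beta}$ on $[0,1]\times T$ is closed, hence constant.
\end{proof}

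Changing the orientation or the spin structure changes only the signs of the $n_\beta$. For small $x\in H^1(L;\RR)$, let $L_x$ be the graph of a small closed form of class $x$ in a Weinstein neighborhood. We fix the sign so that $\beta$ has area $\omega_x(\beta)=\omega(\beta)+\langle x,\partial\beta\rangle$ on $L_x$.

\begin{prop}\label{prop:concave}
Finiteness of $\Psi$ is preserved under Lagrangian isotopy. If $\Psi(L)<\infty$, then for all small $x$
\[\Psi(L_x)=\Psi(L)+\min\{\langle x,\partial\beta\rangle\,|\,\beta\text{ is a leading class of }L\}.\]
\end{prop}

\begin{proof}
Take a diffeomorphism of $X$ which is $C^1$-close to the identity and sends $L$ to $L_x$. It carries $J$ to a tame structure, so the same element $\mm$ serves for $L_x$, with new areas. Given $\delta>0$, tameness gives $|\omega_x-\omega|\leq\delta\omega$ on all of $G$ for small $x$. Hence $\Psi(L)=\infty$ implies $\Psi(L_x)=\infty$.

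If $\Psi(L)<\infty$, choose a gauge in which every non-zero component with $\mu\geq2$ either belongs to a leading class or has area greater than $\Psi(L)$. For small $x$, this element is $\lambda$-reduced for $\omega_x$, where $\lambda$ is the right side of the formula. It has a non-zero $n_\beta$ in area $\lambda$, so $\Psi(L_x)=\lambda$. Thus finiteness is both open and closed along a Lagrangian isotopy.
\end{proof}

\begin{lemma}\label{lem:small}
Fix a symplectic embedding into $X$ of a neighborhood of $T^r\times\{0\}$ in $T^*T^r\times\CC^{n-r}$, where $r<n$. Let $L$ be the image of the product of $T^r\times\{p\}$ with circles centered at $0$ enclosing areas $a_1,\cdots,a_{n-r}$. If $p$ and the $a_i$ are small enough, then $\Psi(L)=\min a_i$.
\end{lemma}

\begin{proof}
Fix a $J$ which is standard on a slightly smaller neighborhood. By the monotonicity lemma, there is $\delta>0$, independent of small $p$ and $a_i$, such that every non-constant sphere and every disk leaving this neighborhood has area at least $\delta$. Disks inside it are constant in the first factor and are Blaschke products in the others. So the disks of least area are the coordinate disks with $a_i$ minimal. They have Maslov index $2$ and are regular, and for each of their classes $\ev_0:\MM_1(\beta)\rightarrow L$ is a diffeomorphism. Hence $n_\beta=\pm1$.
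\end{proof}

\section{Periods of $W_L$}\label{section:period}

\subsection{Parametrized polygons $Y_k(v)$}
For $k\geq1$ and $v\in\ZZ^n$, consider the data $(c,(x_j,\zeta_j)_{j\in\ZZ})$, where
\[c\in\RR^n,\qquad (x_j,\zeta_j)\in\RR^n\times\RR,\qquad (x_{j+k},\zeta_{j+k})=(x_j+v,\zeta_j+1).\]
We think of $(x_j,\zeta_j)$ as points on the graph of a parametrized loop, and of $x=c+\zeta v$ as a straight line approximating that graph. We call $\zeta_j$ the {\bf angles} and $c$ the {\bf offset}. Let $Y_k(v)$ be the quotient by the action of $(m,l)\in\ZZ^n\times\ZZ$ given by
\[(c,x_j,\zeta_j)\mapsto(c+m-lv,\ x_j+m,\ \zeta_j+l).\]
For $k=0$ only the offset remains, and $Y_0(v):=T$.

Shifting the index $j$ defines an action of $\ZZ/k$. The circle $S^1=\RR/\ZZ$ acts by
\[(c,x_j,\zeta_j)\mapsto(c-sv,\ x_j,\ \zeta_j+s).\]
Let $\Omega_{S^1}(Y)=\Omega(Y)^{S^1}[u]$ be the Cartan complex, with differential $d_u=d-u\iota$. For $k\geq1$, the map $(x_1,\zeta_1):Y_k(v)\rightarrow T\times S^1$ is an equivariant affine bundle, so
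\begin{equation}\label{equ:acyclic2}
H^*_{S^1}(Y_k(v))\cong H^*(T)\qquad(k\geq1).
\end{equation}

For $1\leq i\leq k$ we define an insertion
\[\circ_i:Y_k(v)\times_TQ_l(v')\rightarrow Y_{k+l-1}(v+v').\]
Among the vertices $1,\cdots,k$, replace the $i$-th by the $l$ vertices of the polygon rooted at $x_i$, all with angle $\zeta_i$. Add $v'$ to $x_{i+1},\cdots,x_k$, extend periodically, and replace
\begin{equation}\label{equ:offset}
c\mapsto c-\zeta_iv'.
\end{equation}
These maps are $S^1$-equivariant and compatible with cyclic relabeling. Insertions at different vertices commute, and successive insertions agree with the composition of rooted polygons. All of this is immediate from the formulas.

A {\bf chain} $N$ is a collection of linear functionals $N_{k,\beta}$ on $\Omega_{S^1}(Y_k(\partial\beta))$, for $k\geq0$ and $\beta\in G$. For $k\geq1$ we require that cyclic relabeling multiplies $N_{k,\beta}$ by $(-1)^{k-1}$. The boundary $\partial$ is dual to $d_u$.

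A component $\xi_{l,\beta'}$ of $\fg$ acts on a form $\varphi$ by summing the forms $\xi_Y(\circ_i^*\varphi)$ over all cyclic intervals of $l$ consecutive vertices of $\varphi$. For $l=0$, the sum is over the gaps between vertices, and a form with no vertices has one gap. This is the usual action of Hochschild cochains on cyclic words, including the empty word. Dually, chains form a differential graded module over $\fg$. Note that $\xi\cdot N$ depends only on the components of $N$ with $k\geq1$.

\subsection{The chain of centered disks}
A point of $\MM_{k,1}(\beta)$ has a distinguished disk component with a center. The center is the interior marked point, or the node of the sphere tree which contains it. The parametrizations of this component by the unit disk that send $0$ to the center form a circle bundle $P\rightarrow\MM_{k,1}(\beta)$. Over the spherical boundary in (V2), $P$ extends as the circle of directions at the marked point on $L$. Its Euler class there is $\pm\psi$.

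A point of $P$ gives a loop in $T\times S^1$ of class $(\partial\beta,1)$, whose second coordinate is constant on the other disk components. The marked points on the lifted loop define the $(x_j,\zeta_j)$. The possible offsets, that is, the lines in $\RR^n\times\RR$ of direction $(\partial\beta,1)$, form an affine bundle over $\MM_{k,1}(\beta)$. A section of this bundle gives an equivariant map $\ev:P\rightarrow Y_k(\partial\beta)$.

\begin{lemma}\label{lem:coherent}
There are cyclically invariant offsets and connections $\theta$ on the bundles $P$ with the following property. On each face $\MM_{k,1}(\beta)\times_L\MM_{l+1}(\beta')$, the connection is pulled back from the first factor, and $\ev$ is given by the insertion $\circ_i$.
\end{lemma}

\begin{proof}
We first make preliminary choices on the spaces without collars. For $k\geq1$ take
\[\theta=\frac1k\sum_{j=1}^kd\zeta_j,\qquad c=\frac1k\sum_{j=1}^k(x_j-\zeta_j\partial\beta).\]
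For $k=0$, make any choice using a partition of unity. These spaces never occur as factors of a face.

Now consider a point of a collar, and a subset $S$ of its boundary nodes. Cut the disk along $S$. The preliminary choices on the piece containing the center induce a connection $\theta^S$ and, through (\ref{equ:offset}), an offset $c^S$. Let $\chi:[0,1]\rightarrow[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Take the convex combinations of the $\theta^S$ and of the $c^S$ with coefficients
\[\prod_{e\in S}\chi(t_e)\prod_{e\notin S}(1-\chi(t_e)).\]
These fit together smoothly along $t_e=0$. On the face $t_e=1$, only the sets containing $e$ contribute, and the nodes beyond $e$ have no effect. This is the required property.
\end{proof}

Let $N_{k,\beta}(\varphi)$ be the integral over $\MM_{k,1}(\beta)$ of the Chern-Weil form of $\ev^*\varphi$ with respect to $\theta$. The Chern-Weil map takes horizontal parts and substitutes $d\theta$ for $u$. By (V2), (V3) and Lemma \ref{lem:coherent},
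\begin{equation}\label{equ:module}
\partial N+\mm\cdot N=\sigma,
\end{equation}
where $\sigma$ is integration over the spherical boundary.

The only components of $\sigma$ are $\sigma_{0,\alpha}$ with $\partial\alpha=0$. They are functionals on $\Omega_{S^1}(Y_0(0))=\Omega(T)[u]$. On the spherical boundary, the offset is homotopic to the evaluation map to $L$. So if $\vol$ is the standard volume form of $T$ and $\mu(\alpha)=2d$, the string equation gives
\begin{equation}\label{equ:sphere}
\sigma_{0,\alpha}(u^{d-1}\vol)=\pm\sum_{A\mapsto\alpha}\langle\tau_{d-1}(\pt),1\rangle_A=\pm\GW(\alpha).
\end{equation}

\subsection{Proof of Theorem \ref{thm:period}}\label{section:periodproof}
Define the {\bf weight} of a class by
\[\wt(\beta):=\omega(\beta)-\tfrac12\Psi(L)\mu(\beta).\]
It is additive, and a non-zero class of $G$ with $\wt\leq0$ has $\mu\geq2$. Disks of Maslov index at most zero, which are the ones that may obstruct Floer theory, have positive weight. The next lemma lets us discard them.

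\begin{lemma}\label{lem:weight}
We may modify $\mm$ and $N$ so that $\mm_{k,\beta}=0$ whenever $\wt(\beta)<0$, and $N_{k,\beta}=0$ whenever $\wt(\beta)<0$ and $k\geq1$. The modification preserves equations (\ref{equ:MC}) and (\ref{equ:module}), the chain $\sigma$, and the components with $\beta=0$. Afterwards, $\mm_{0,\beta}=n_\beta$ for all $\beta$ of weight zero and Maslov index two.
\end{lemma}

\begin{proof}
Replacing $(\mm,N)$ by $(e^\xi\cdot\mm,e^\xi N)$ preserves (\ref{equ:module}), because $\xi\cdot\sigma=0$. So we may assume that $\mm$ is $\Psi(L)$-reduced.

Any remaining component of $\mm$ of negative weight has $\mu\geq4$, hence negative degree. The first such component is closed by (\ref{equ:MC}), since each quadratic term has an earlier factor of negative weight. By (\ref{equ:acyclic}), a gauge transformation removes it. We remove all of them by induction, and the numbers $n_\beta$ are not affected.

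Next, let $N_{k,\beta}$ be the first non-zero component with $k\geq1$ and $\wt(\beta)<0$. It is a cycle by (\ref{equ:module}), for the same reason. Its dimension is $n+\mu(\beta)+k-1>n$. By (\ref{equ:acyclic2}) and averaging over $\ZZ/k$, it equals $\partial K$ for a chain $K$ with the single component $(k,\beta)$. Replace $N$ by $N-\partial K-\mm\cdot K$. This preserves (\ref{equ:module}), since $(\partial+\mm\,\cdot)^2=0$. It removes $N_{k,\beta}$ and otherwise changes only later components. We conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:period}]
Apply Lemma \ref{lem:weight}. If $\wt(\alpha)<0$, then $\sigma_{0,\alpha}=\partial N_{0,\alpha}$. So $\GW(\alpha)=0$ by (\ref{equ:sphere}), and the coefficient of $e^\alpha$ in $W_L^d$ vanishes too. Assume now that $\wt(\alpha)=0$. The weight zero part of (\ref{equ:module}) involves only the weight zero parts of $\mm$ and $N$. We evaluate it on an explicit collection of forms.

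For a tuple $\gamma=(\gamma_1,\cdots,\gamma_k)$ of leading classes, put $n_\gamma=\prod n_{\gamma_j}$ and $\beta_\gamma=\alpha-\sum\gamma_j$. Since $\partial\alpha=0$, the map
\[b_\gamma:Y_k(\partial\beta_\gamma)\rightarrow T,\qquad b_\gamma=c-\sum_{j=1}^k\zeta_j\,\partial\gamma_j\]
is $S^1$-invariant. So $b_\gamma^*\vol$ is $d_u$-closed. Let $\Phi_0:=u^{d-1}\vol$, placed in the component $(0,\alpha)$. Define
\begin{align*}
\Phi_k&:=\frac{u^{d-1-k}}{k}\sum_\gamma n_\gamma\,b_\gamma^*\vol\wedge d\zeta_1\wedge\cdots\wedge d\zeta_k&&(1\leq k\leq d-1),\\
R_k&:=u^{d-k}\sum_\gamma n_\gamma\,b_\gamma^*\vol\wedge d\zeta_2\wedge\cdots\wedge d\zeta_k&&(1\leq k\leq d).
\end{align*}
Here the sums run over $k$-tuples, and the term of $\gamma$ is placed in the component $(k,\beta_\gamma)$.

We compute modulo signed cyclic relabeling, which does not change the value of a chain. First, $d_u\Phi_0=0$. Since $d_u(d\zeta_j)=-u$, and the $k$ resulting terms are cyclically equivalent,
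\[d_u\Phi_k=\pm R_k\qquad(1\leq k\leq d-1).\]
Next, let a component $\mm_{l,\beta'}$ of weight zero act on $\Phi_k$.
\begin{itemize}
\item If $l\geq2$, the insertion makes two angles equal. So $\Phi_k$ pulls back to zero.
\item If $l=1$, then $\beta'\neq0$ and $\mm_{1,\beta'}$ has negative degree. The pullback of $\Phi_k$ involves only the offset and the angles, so the result has the factor $\mm_{1,\beta'}(1)$. This is a form of negative degree, hence zero.
\item If $l=0$, then $\mm_{0,\beta'}$ is $n_{\beta'}$ for a leading class, and zero otherwise. By (\ref{equ:offset}), the pullback of $b_\gamma$ is $b_{\gamma'}$, where $\gamma'$ is obtained by inserting $\beta'$ in $\gamma$. The new vertex carries no $d\zeta$, and the contributions of the gaps are cyclically equivalent.
\end{itemize}
Thus $\mm$ sends $\Phi_k$ to $\pm R_{k+1}$ for $0\leq k\leq d-1$. Evaluating (\ref{equ:module}) on $\Phi_0,\cdots,\Phi_{d-1}$ in turn, we get
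\[\sigma_{0,\alpha}(u^{d-1}\vol)=\pm N(R_1)=\pm N(R_2)=\cdots=\pm N(R_d).\]

For a $d$-tuple $\gamma$, the class $\beta_\gamma$ has area zero. So only tuples with $\sum\gamma_j=\alpha$ contribute to $N(R_d)$, and their contributions are integrals over the constant disks $\MM_{d,1}(0)$.

On the collars of this space, two angles agree and $\theta$ is a linear combination of the $d\zeta_j$. The $d-1$ horizontal forms $d\zeta_j-\theta$, $j\geq2$, are then linearly dependent, and the integrand vanishes. Away from the collars, the space is the product of $T$ with the simplex $0=\zeta_1<\zeta_2<\cdots<\zeta_d<1$, and the offset is the projection to $T$. There $\theta=\frac1d\sum d\zeta_j$, so
\[b_\gamma^*\vol\wedge(d\zeta_2-\theta)\wedge\cdots\wedge(d\zeta_d-\theta)=\frac1d\,\vol\wedge d\zeta_2\wedge\cdots\wedge d\zeta_d.\]
The simplex has volume $1/(d-1)!$. Therefore
\[N(R_d)=\pm\frac1{d!}\sum_{\gamma_1+\cdots+\gamma_d=\alpha}n_{\gamma_1}\cdots n_{\gamma_d},\]
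and the theorem follows from (\ref{equ:sphere}).
\end{proof}

\begin{corollary}\label{cor:criterion}
Suppose that $\Psi(L)<\infty$ and that $\Psi(L_x)\leq\Psi(L)$ for all small $x$. Then there is a class $A$ with $d=c_1(A)\geq2$, $\omega(A)=d\,\Psi(L)$ and $\langle\tau_{d-2}(\pt)\rangle_A\neq0$. In particular, $X$ is uniruled.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:concave}, the convex hull of the boundaries of the leading classes contains $0$. For a generic character $\rho:H_2(X,L;\ZZ)\rightarrow\CC^*$, this convex hull is the Newton polytope of the Laurent polynomial $\sum n_\beta\rho(\beta)z^{\partial\beta}$.

By \cite{DvdK}, if the Newton polytope of a complex Laurent polynomial contains $0$, then some positive power of the polynomial has a non-zero constant term. So some $W_L^d$ has a non-zero coefficient at a class $\alpha$ with $\partial\alpha=0$. Theorem \ref{thm:period} gives $\GW(\alpha)\neq0$, which provides $A$.

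Finally, a non-zero genus zero descendant invariant with a point insertion, in a non-zero class, implies uniruledness (\cite[Section 4]{HLR}).
\end{proof}

\section{Proof of the main results}\label{section:proof}

\subsection{Elementary geometry of almost toric fibrations}
Let $\pi:X\rightarrow B$ be an ATF, with fibers $F_b=\pi^{-1}(b)$. For a function $g$ on $B$, write $X_g$ for the Hamiltonian vector field of $g\circ\pi$.

\begin{lemma}\label{lem:c1}
In Theorem \ref{thm:intromain}, conditions (i), (ii) and (iii) are equivalent, and they follow from (iv).
\end{lemma}

\begin{proof}
For local coordinates $g_1,\cdots,g_n$ on $B$, the products $X_{g_1}\wedge\cdots\wedge X_{g_n}$ define a section of $\Lambda^n_\CC TX$ twisted by a real line bundle. By the local models, it vanishes with multiplicity one along the immersed symplectic hypersurface $\pi^{-1}(\partial B)$, and elsewhere only in codimension four. So this hypersurface is dual to the real class $c_1$, which proves the first claim. A non-zero invariant $\langle\pt,a_2,\cdots,a_k\rangle_A$ with $A\neq0$ requires $c_1(A)\geq2$ by the dimension formula, which proves the second.
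\end{proof}

Let $\Delta\subseteq B$ be the image of the points with a focus-focus block. Given $b\in B$, cover $F_b$ by finitely many model charts centered on $F_b$. Their focus-focus blocks define finitely many complex functions $q_i$ near $b$. Near $b$, the set $\Delta$ is the union of the codimension two {\bf sheets} $\{q_i=0\}$. In particular, the set $B^\circ=B\setminus(\partial B\cup\Delta)$ of regular values is connected and dense. We call a regular value near $b$ {\bf generic} if all the $\im q_i$ are non-zero there. Finitely many further charts may be added to the list when convenient.

Let $V$ be a neighborhood of $b$ and let $a$ be a closed $1$-form on $\pi^{-1}(V)$. Define a vector field $v_a$ on $V\cap B^\circ$ by letting $v_a(g)(p)$ be the mean of $a(X_g)$ over the torus $F_p$. Under $T_pB\cong H^1(F_p;\RR)$, it corresponds to $[a|_{F_p}]$. It has the following properties near $b$.
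\begin{itemize}
\item It is bounded in smooth coordinates on $B$.
\item It preserves the functions $\im q_i$ and the elliptic coordinates, because their Hamiltonian flows have closed orbits which are contractible in $\pi^{-1}(V)$. So the trajectory $p(t)$ of a generic point stays generic, and it exists for a uniform time in both directions.
\item Let $\phi^t$ be the local flow of the symplectic vector field dual to $a$, with the sign for which $\phi^t(F_p)$ and $F_{p(t)}$ have the same flux. Then $t\mapsto\phi^{-t}(F_{p(t)})$ is an exact Lagrangian isotopy in $\pi^{-1}(V)$.
\end{itemize}

\begin{lemma}[{\bf Leaving a sheet}]\label{lem:escape}
Let $\{q_1=0\}$ be a sheet through $b$, and put $f=\re q_1$. There is a closed $1$-form $a$ near $F_b$ with the following property. For every small $t>0$, there is $\delta>0$ such that $f(p(t))\geq\delta$ for all generic $p$ close enough to $b$.
\end{lemma}

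\begin{proof}
We construct $a$ so that, near $b$,
\begin{equation}\label{equ:cone}
0<|v_a|\leq C\,v_a(f)
\end{equation}
in smooth coordinates. We then show that trajectories cannot stay close to $b$ for time $t$. Together these give the lemma, since by (\ref{equ:cone}) the increase of $f$ along a trajectory is at least its length divided by $C$.

\emph{Construction of $a$.} The loci $\{z=w=0\}$ of the focus-focus blocks are the local branches of a compact immersed submanifold $Z\rightarrow X$ of codimension four. Let $K$ be the connected component of the preimage of $b$ in $Z$ which contains the block defining $q_1$. It is compact, and open in this preimage. Each branch maps openly onto its sheet, so all blocks along $K$ define the same germ of a sheet at $b$.

In a chart along $K$ with focus-focus coordinate $q=\bar zw$, we can therefore write $f=\kappa\re q+\kappa'\im q$ with smooth functions $\kappa,\kappa'$ on $B$. The field $X_f$ vanishes on $Z$ near $K$, and its normal eigenvalues along $K$ are $\pm\kappa(b)\pm i\kappa'(b)$. They are locally constant on $K$, so $|\kappa(b)|=1$ in every chart.

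We work in an immersed tubular neighborhood of $Z$ near $K$, and let $r$ be the distance to $Z$. In each chart, for one choice of sign, the function $h_\nu=\pm(|z|^2-|w|^2)$ satisfies $X_fh_\nu\geq C^{-1}r^2$. Patch the $h_\nu$ into a function $h$ by a partition of unity. Since $X_f=O(r)$ and $h_\nu=O(r^2)$, we still have $X_fh\geq C^{-1}r^2$ near $K$, with a larger $C$. For each coordinate function $g$ on $B$, the field $X_g$ is tangent to $Z$, so $|X_gh|\leq Cr^2$.

A point of $F_b$ in one of these charts has $z=0$ or $w=0$. If it is not on $Z$, then $h_\nu$ is positive or negative there according as the point lies on the local unstable or stable set of $K$ for $X_f$. This does not depend on the chart. So $h\neq0$ on $F_b\setminus Z$ near $K$.

Choose a small compact neighborhood $U$ of $K$ such that $\partial U$ contains no point of $Z$ over $b$. For suitable $\eta>0$ and $V$, we have $|h|>2\eta$ on the part of $\partial U$ over $V$. Let $\chi$ be non-decreasing, locally constant outside $(-\eta,\eta)$, with $\chi'(0)>0$. Over $V$, the form $d\chi(h)$ vanishes near $\partial U$. Its pushforward under the immersion, extended by zero, is a closed $1$-form $a$ on $\pi^{-1}(V)$.

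Pointwise we have $|a(X_g)|\leq C^2a(X_f)$. Moreover, $a(X_f)$ is positive somewhere on each regular fiber near $F_b$. This proves (\ref{equ:cone}).

\emph{Trajectories leave.} By (\ref{equ:cone}), $a$ is not exact on any neighborhood of $F_b$. The fiber $F_b$ is compact and locally contractible, so it contains a loop $\ell$ with $\int_\ell a\neq0$. After a homotopy, $\ell$ is a concatenation of arcs, each lying in a small product chart in $\pi^{-1}(V)$, with endpoints off the image of $Z$. Add these charts to our list. Through each endpoint choose a section of $\pi$ which is smooth in the square roots of the elliptic coordinates and in the remaining coordinates.

Suppose $p(s)$, $0\leq s\leq t$, is a generic trajectory which stays within distance $\epsilon$ of $b$. Inside each chart, join the two sections by an arc in $F_{p(0)}$ which winds at most once in each circle direction, and continue these arcs along the trajectory. We get loops $\ell_s\subseteq F_{p(s)}$, homotopic to $\ell$ in $\pi^{-1}(V)$. By the definition of $v_a$, they sweep out symplectic area $\pm t\int_\ell a$.

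On the other hand, we can compute this area by Stokes' formula. In each chart, use the primitive of $\omega$ given on the three kinds of blocks, up to sign, by
\[x\,dy,\qquad \tfrac12(x^2+y^2)\,d\arg(x+iy),\qquad \re(\bar w\,dz)=\re q\;d\log|z|+\im q\;d\arg z.\]
Along an arc, $\log|z|$ changes by $O(\log|q|^{-1})$. The angles change by amounts which are bounded independently of $s$. Indeed, at an endpoint either $\arg z$ or $\arg w=\arg z+\arg q$ is nearly constant, and $\arg q$ stays in an interval of length $\pi$ because $\im q$ is a non-zero constant. So the integrals over the arcs tend to $0$ with $\epsilon$. At an endpoint, the two primitives differ by the differential of a fixed function, so these contributions also tend to $0$. For small $\epsilon$ this contradicts $t\int_\ell a\neq0$.
\end{proof}

\subsection{Proof of the main Theorem}
By Lemma \ref{lem:c1}, the following statement completes the proof of Theorem \ref{thm:intromain}.

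\begin{theorem}\label{thm:main}
Suppose $\partial B\neq\emptyset$. Then $H:=\sup_{p\in B^\circ}\Psi(F_p)$ is finite, and there is a class $A$ with
\[d=c_1(A)\geq2,\qquad\omega(A)=dH,\qquad\langle\tau_{d-2}(\pt)\rangle_A\neq0.\]
In particular, $X$ is uniruled.
\end{theorem}

\begin{proof}
Near a fiber over $\partial B\setminus\Delta$, the fibration is the standard one on $T^*T^r\times\CC^{n-r}$ (\cite{Eliasson,DM}). By Lemma \ref{lem:small}, nearby regular fibers have finite height. Since $B^\circ$ is connected, Proposition \ref{prop:concave} shows that all regular fibers have finite height.

Consider triples $(V,\varphi,b)$, where $V\subseteq B$ is open, $b\in V$, and $\varphi:\pi^{-1}(V)\rightarrow X$ is a symplectic embedding. For $p\in V\cap B^\circ$, put $\Psi_\varphi(p):=\Psi(\varphi(F_p))$. Call the triple {\bf extremal} if
\[\Psi_\varphi\text{ is finite},\qquad\Psi_\varphi\leq H,\qquad\limsup_{p\rightarrow b}\Psi_\varphi(p)=H.\]
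Here $H=\infty$ is allowed for now. The function $\Psi_\varphi$ is continuous by Proposition \ref{prop:concave}. Since $B$ is compact, there is an extremal triple $(B,\mathrm{id},b_0)$.

\emph{Claim.} If $(V,\varphi,b)$ is extremal and $b$ lies on a given sheet, then there is an extremal triple $(V',\varphi',b')$ with $b'$ arbitrarily close to $b$ and not on this sheet.

Take $a$ from Lemma \ref{lem:escape}. Choose a small neighborhood $V'$ of $b$, then a much smaller time $t>0$, and put $\varphi':=\varphi\circ\phi^{-t}$ on $\pi^{-1}(V')$. The function $\Psi_{\varphi'}$ is finite by Proposition \ref{prop:concave}. Exact Lagrangian isotopies are Hamiltonian, so by Lemma \ref{lem:invariant}
\[\Psi_{\varphi'}(p(t))=\Psi_\varphi(p)\]
for generic $p$ with $p(t)\in V'$. Every generic point of $V'$ has the form $p(t)$. By continuity, $\Psi_{\varphi'}\leq H$ on $V'\cap B^\circ$.

Now choose generic points $p_j\rightarrow b$ with $\Psi_\varphi(p_j)\rightarrow H$. A subsequence of the $p_j(t)$ converges to a point $b'\in V'$ at distance $O(t)$ from $b$. The triple $(V',\varphi',b')$ is extremal, and $f(b')>0$ by Lemma \ref{lem:escape}. This proves the claim.

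There are finitely many sheets in our list at $b_0$, and each is closed. So after finitely many applications of the claim, we reach an extremal triple $(V,\varphi,b)$ with $b\notin\Delta$. If $b\in\partial B$, then Lemma \ref{lem:small} gives $\Psi_\varphi(p)\rightarrow0$ as $p\rightarrow b$, which contradicts $H>0$. Hence $b\in B^\circ$.

The torus $L=\varphi(F_b)$ has $\Psi(L)=H$, so $H$ is finite. The tori $\varphi(F_p)$ with $p$ near $b$ realize all small fluxes $x\in H^1(L;\RR)$, so $\Psi(L_x)\leq\Psi(L)$. The theorem now follows from Corollary \ref{cor:criterion}.
\end{proof}

\subsection{Further discussions}
\begin{itemize}
\item {\bf (The maximal height)} Theorem \ref{thm:period} also gives $\GW(\alpha)=0$ whenever $\omega(\alpha)<dH$. So $H$ is the minimum of the ratio $\omega/c_1$ over the classes $\alpha$ with $\GW(\alpha)\neq0$. For the toric fibration of $\mathbb{CP}^n$ with lines of area $1$, we have $H=\frac1{n+1}$, attained at the Clifford torus. There are $n+1$ leading classes, and the theorem recovers $\langle\tau_{n-1}(\pt)\rangle_{\mathrm{line}}=\pm1$.

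\item {\bf (Other singular fibers)} The focus-focus model was used only for the connectedness of $B^\circ$ and for sliding a point off $\Delta$ along the fields $v_a$. Corollary \ref{cor:criterion} involves no fibration at all. It may therefore be useful for the more general singular fibrations of mirror symmetry, which we have not treated.

\item {\bf (Comparison with \cite{LMN})} In dimension four, \cite{LMN} also constructs an ATF from any log Calabi-Yau divisor. We make no such claim in higher dimensions, and we do not classify the uniruled manifolds that occur. It would be interesting to know whether an almost toric manifold whose base is a ball always has a non-zero genus zero invariant with two point constraints.
\end{itemize}

\begin{thebibliography}{FOOO20}
\bibitem[CM18]{CM} K. Cieliebak and K. Mohnke, \emph{Punctured holomorphic curves and Lagrangian embeddings}, Invent. Math. 212 (2018).
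\bibitem[DM91]{DM} J.-P. Dufour and P. Molino, \emph{Compactification d'actions de $\RR^n$ et variables action-angle avec singularit\'es}, in Symplectic geometry, groupoids, and integrable systems, Springer, 1991.
\bibitem[DvdK98]{DvdK} J. J. Duistermaat and W. van der Kallen, \emph{Constant terms in powers of a Laurent polynomial}, Indag. Math. 9 (1998).
\bibitem[Eli90]{Eliasson} L. H. Eliasson, \emph{Normal forms for Hamiltonian systems with Poisson commuting integrals---elliptic case}, Comment. Math. Helv. 65 (1990).
\bibitem[Fuk06]{Fukaya06} K. Fukaya, \emph{Application of Floer homology of Lagrangian submanifolds to symplectic topology}, in Morse theoretic methods in nonlinear analysis and in symplectic topology, Springer, 2006.
\bibitem[Fuk10]{Fukaya10} K. Fukaya, \emph{Cyclic symmetry and adic convergence in Lagrangian Floer theory}, Kyoto J. Math. 50 (2010).
\bibitem[FOOO09]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.
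\bibitem[FOOO20]{FOOO2} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Kuranishi structures and virtual fundamental chains}, Springer, 2020.
\bibitem[HLR08]{HLR} J. Hu, T.-J. Li and Y. Ruan, \emph{Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. 172 (2008).
\bibitem[Iri20]{Irie} K. Irie, \emph{Chain level loop bracket and pseudo-holomorphic disks}, J. Topol. 13 (2020).
\bibitem[LS10]{LS} N. C. Leung and M. Symington, \emph{Almost toric symplectic four-manifolds}, J. Symplectic Geom. 8 (2010).
\bibitem[LMN23]{LMN} T.-J. Li, J. Min and S. Ning, \emph{Almost toric presentations of symplectic log Calabi-Yau pairs}, arXiv:2303.09964.
\bibitem[Liu96]{Liu} A.-K. Liu, \emph{Some new applications of general wall crossing formula, Gompf's conjecture and its applications}, Math. Res. Lett. 3 (1996).
\bibitem[McD09]{McDuff} D. McDuff, \emph{Hamiltonian $S^1$-manifolds are uniruled}, Duke Math. J. 146 (2009).
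\bibitem[MM86]{MM} Y. Miyaoka and S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986).
\bibitem[OO96]{OO} H. Ohta and K. Ono, \emph{Notes on symplectic $4$-manifolds with $b_2^+=1$, II}, Internat. J. Math. 7 (1996).
\bibitem[RWZ23]{RWZ} T. Ratiu, C. Wacheux and N. T. Zung, \emph{Convexity of singular affine structures and toric-focus integrable Hamiltonian systems}, Mem. Amer. Math. Soc. 287 (2023).
\bibitem[STV18]{STV} E. Shelukhin, D. Tonkonog and R. Vianna, \emph{Geometry of symplectic flux and Lagrangian torus fibrations}, arXiv:1804.02044.
\bibitem[Sym03]{symington} M. Symington, \emph{Four dimensions from two in symplectic topology}, Proc. Sympos. Pure Math. 71, 2003.
\bibitem[Ton18]{Tonkonog} D. Tonkonog, \emph{String topology with gravitational descendants, and periods of Landau-Ginzburg potentials}, arXiv:1801.06921.
\bibitem[Wan22]{Wang} Y. Wang, \emph{A cocyclic construction of $S^1$-equivariant homology and application to string topology}, preprint, 2022.
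\bibitem[Yua26]{Yuan} H. Yuan, \emph{Existence of pseudo-holomorphic disks via non-archimedean disk potentials}, arXiv:2606.13122.
\end{thebibliography}
\end{document}
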